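# Euler systems without a rank-one element, with applications to Mazur's main conjecture and Rankin–Selberg convolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Euler system bound for Selmer groups without assuming that some Galois element has rank-one coinvariants. We deduce Kato's integral divisibility for every residually irreducible newform at every odd prime. Together with earlier work, this completes the proof of Mazur's main conjecture for elliptic curves over $\mathbf Q$ at all odd good ordinary primes. We also prove the vanishing of Bloch–Kato Selmer groups at non-vanishing critical values of Rankin–Selberg $L$-functions, including for forms of trivial nebentypus.

## 1. Introduction

### 1.1. The problem and previous results

The standard theorems bounding Selmer groups by Euler systems [Ru00, MR, Ka, KLZ] assume:

> **(τ)** Some $\tau\in G_{\mathbf Q(\mu_{p^\infty})}$ has $T/(\tau-1)T$ free of rank one.

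Bounds up to powers of $p$ need the same condition for $T[1/p]$. The ultra-Kolyvagin systems of Loeffler–Zerbes [LZ25] retain (τ). The application to rational elliptic curves in Bullach–Burns [BB] assumes that the image contains $\mathrm{SL}_2(\mathbf Z_p)$. The preprint [TC] proves finiteness for a particular representation for which (τ) can fail, using one Kolyvagin prime with Frobenius near the identity.

Hypothesis (τ) is the obstacle in two well-known problems.

**Mazur's main conjecture.** Let $E/\mathbf Q$ have good ordinary reduction at an odd prime $p$. The conjecture is known for CM curves [Ru91] and when $E[p]$ is reducible [CGS, KY]. For irreducible $E[p]$, the best results are those of Burungale–Castella–Skinner [BCS] and Yan–Zhu [YZ], which build on work of Kato, Skinner–Urban and Wan. They give the conjecture up to a power of $p$, and exactly under (τ). But (τ) fails whenever the mod $p$ image has order prime to $p$. This happens for infinitely many non-CM curves when $p=3,5,7$.

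**Rankin–Selberg convolutions.** The Selmer bounds for $f\otimes g$ in [KLZ, LZ16, LZ25] assume (τ). If the characters satisfy $\varepsilon_f\varepsilon_g=1$, then $G_{\mathbf Q(\mu_{p^\infty})}$ acts through $\mathrm{SO}_4$. Every fixed space then has even dimension, so (τ) fails at every prime, even rationally [Lo]. Studnia [St] found further obstructions.

### 1.2. The main theorem

Throughout, $p$ is odd and $\mathcal O$ is the ring of integers of a finite extension of $\mathbf Q_p$. Let $R$ be $\mathcal O$ or a power series ring over $\mathcal O$ in finitely many variables. Let $\Sigma\ni p$ be a finite set of primes. Let $G$ be the Galois group of the maximal extension of $\mathbf Q$ unramified outside $\Sigma\cup\{\infty\}$, and let $T$ be a finite free $R$-module with a continuous $G$-action.

For $v\in\Sigma$, fix a submodule $\mathcal F_v\subset H^1(\mathbf Q_v,T)$ with torsion-free quotient. Let $\mathrm{Sel}_{\mathcal F}\subset H^1(G,T)$ be the resulting Selmer group. Let $\mathfrak X_{\mathcal F}$ be the Pontryagin dual of
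$$\{y\in H^1(G,\operatorname{Hom}_{\rm cts}(T,\mu_{p^\infty})) : \operatorname{loc}_v y\perp\mathcal F_v\text{ for all }v\in\Sigma\}.$$

**Definition.** A class $c\in\mathrm{Sel}_{\mathcal F}$ is an *$\mathcal F$-norm* if it has the following property. Let $m$ be squarefree and prime to $\Sigma$. Let $F\subset\mathbf Q(\mu_m)$ have $p$-power degree, with all primes of $\Sigma$ totally split in $F$. Then there is $c_{m,F}\in H^1(F,T)$, unramified outside $\Sigma$ and $m$, such that
$$\operatorname{loc}_w c_{m,F}\in\mathcal F_v\quad(w\mid v\in\Sigma),\qquad \operatorname{cor}_{F/\mathbf Q}c_{m,F}=\prod_{q\mid m}\det(1-q^{-1}\mathrm{Frob}_q\mid T)\cdot c .$$

Here $\mathrm{Frob}_q$ is arithmetic Frobenius. The bottom class of an Euler system is an $\mathcal F$-norm if the system satisfies local conditions that corestrict into $\mathcal F$.

Let $\mathfrak p\subset R$ be a prime of height $0$ or $1$, with residue field $\kappa$. Put $V=T\otimes\kappa$ and $V'=\operatorname{Hom}(V,\kappa)(1)$. Let $H\subset G$ be the subgroup acting trivially on $V$ and on $\mu_{p^\infty}$. Put $K_\Sigma=\mathbf Q(\mu_{p^\infty},\ell^{1/p^\infty}:\ell\in\Sigma)$.

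**Theorem A.** *Assume:*

- **(H1)** *$V$ is absolutely irreducible and has no nonzero symmetric $G$-equivariant pairing $V\times V\to\kappa(1)$.*
- **(H2)** *Some $\sigma\in G$ fixing $K_\Sigma$ has no nonzero fixed vector in $V$.*
- **(H3)** *$H^1(G/H,V)=H^1(G/H,V')=0$.*

*Then every $\mathcal F$-norm $c$ satisfies*
$$c\in\operatorname{Fitt}_{R_{\mathfrak p}}(\mathfrak X_{\mathcal F,\mathfrak p})\cdot\mathrm{Sel}_{\mathcal F,\mathfrak p}.$$
*In particular, if $c$ is not torsion, then $\mathfrak X_{\mathcal F}$ is torsion.*

For $\mathfrak p$ of height one, this bounds the length of $\mathfrak X_{\mathcal F,\mathfrak p}$ by the divisibility index of $c$, with no error term. Hypothesis (H2) is a slight strengthening of (Hyp1b) of [LZ25], where it is assumed in addition to (τ).

### 1.3. Applications

**Theorem B.**

1. *Let $f$ be a newform of weight at least $2$ and any level. Let $T$ be a stable lattice in its representation at a place above the odd prime $p$, and suppose the reduction of $T$ is irreducible. In the notation of [Ka, §12], $Z(f,T)\subset\mathbf H^1(T)$, and*
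$$\operatorname{length}\mathbf H^2(T)_{\mathfrak p}\le\operatorname{length}\bigl(\mathbf H^1(T)/Z(f,T)\bigr)_{\mathfrak p}$$
*for every height-one prime $\mathfrak p\ni p$ of the Iwasawa algebra.*

2. *Let $E/\mathbf Q$ be any elliptic curve and $p$ any odd prime of good ordinary reduction. Then*
$$\operatorname{char}X(E/\mathbf Q_\infty)=(L_p(E))\quad\text{in }\mathbf Z_p[[\operatorname{Gal}(\mathbf Q_\infty/\mathbf Q)]].$$

The primes $\mathfrak p\not\ni p$ in (1) are covered by [Ka, Theorem 12.5(3)]. In (2), $X(E/\mathbf Q_\infty)$ is the dual Selmer group over the cyclotomic $\mathbf Z_p$-extension, and $L_p(E)$ is normalised by the Néron period. What is new in (2) is the upper bound on the $\mu$-invariant when (τ) fails. The other inputs are quoted.

Now let $f,g$ be cuspidal newforms of weights $r>r'\ge1$ and levels $N_f,N_g$. Let $M$ be the tensor product of their cohomological $p$-adic representations, and put
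$$L(f,g,s)=L_{(N_fN_g)}(\varepsilon_f\varepsilon_g,2s+2-r-r')\sum_n a_n(f)a_n(g)n^{-s}.$$
We impose the local conditions of [LZ25, §9]:

> **(P)** $p\ge5$ and $p\nmid N_fN_g$. Both Hecke polynomials at $p$ have distinct roots. No product of a root for $f$ and a root for $g$ is a power of $p$.

**Theorem C.** *Assume (P), and that at least one of $f,g$ has weight at least $2$ and is not CM.*

1. *Let $s$ be an integer with $r'\le s\le r-1$ and $L(f,g,s)\ne0$. If $2s=r+r'$ and $\varepsilon_f\varepsilon_g=1$, assume also that $(N_f,N_g)=1$. Then*
$$H^1_{\rm f}(\mathbf Q,M(s))=H^1_{\rm f}(\mathbf Q,M^*(1-s))=0.$$

2. *Suppose $f,g$ are ordinary, non-Eisenstein and $p$-distinguished. Let $\mathfrak X_{\rm Gr}$ be the dual Greenberg Selmer group over $\mathbf Q(\mu_{p^\infty})$, and let $L_p(f,g)$ be Hida's $p$-adic $L$-function. Then*
$$\operatorname{length}\mathfrak X_{{\rm Gr},\mathfrak p}\le\operatorname{ord}_{\mathfrak p}L_p(f,g)$$
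*at every height-one prime $\mathfrak p\not\ni p$, except possibly at two primes when $\varepsilon_f\varepsilon_g=1$.*

For example, take $f=\Delta$ and let $g$ be attached to any elliptic curve $E/\mathbf Q$. All critical values are nonzero, by the Euler product, non-vanishing on the edge of the critical strip, and the functional equation. So $H^1_{\rm f}(\mathbf Q,M(s))=0$ for $2\le s\le11$, at every good prime $p\ge5$ with $a_p(\Delta)\ne p^5a_p(E)$.

### 1.4. Method and credit

We start from the idea of Sweeting [Sw] and Loeffler–Zerbes [LZ25]: patch classes along *ultraprimes*, carrying their local conditions to the limit. We apply it to the Euler system classes themselves, at primes whose Frobenius has no eigenvalue $1$. This deforms the Selmer complex over a power series ring, and $c$ deforms with it.

The first-order terms of the deformation are tame height pairings, in the sense of Mazur–Tate [MT] and Nekovář [Ne]. We vary them by multiplying Frobenius by commutators. They become so generic that the deformed class must be a combination of maximal minors.

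Several ingredients have antecedents. Heisenberg extensions are used to compute cup products in [Sh]. Auxiliary primes with invertible Euler factors appear in [KN]. Twists that are trivial at all bad places appear in [BT], following manuscripts of OpenAI. Our patching of complexes is in the style of Taylor–Wiles.

## 2. Selmer complexes

Put $D=R_{\mathfrak p}$, which is a field or a discrete valuation ring, and put $A=R/\mathfrak p$. Write $T_B=T\otimes_RB$ and $T'_B=\operatorname{Hom}_B(T_B,B)(1)$. Cohomology of $V$ or $V'$ means continuous cohomology of $T_A$ or $T'_A$, tensored with $\kappa$. Fix decomposition groups $G_v$ for $v\in\Sigma$. For a finite set $Q$ of primes outside $\Sigma$, let $G^Q$ be the analogue of $G$ for $\Sigma\cup Q$.

Consider the subcomplex of $\bigoplus_{v\in\Sigma}C^\bullet(G_v,T)$ consisting of all $0$-cochains and the $1$-cocycles with class in $\bigoplus\mathcal F_v$. Since $R$ is regular, it has a bounded finite free resolution $U$ in degrees $\le1$. Let $i:U\to\bigoplus C^\bullet(G_v,T)$ be the resulting map. Its cone $U^-$ satisfies
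$$H^j(U^-)=0\quad(j\le0),\qquad H^1(U^-)=\bigoplus_v H^1(G_v,T)/\mathcal F_v. \tag{1}$$

Let $B$ be a local $R$-algebra that is finitely generated as an $R$-module. Let $\psi:G^Q\to B^\times$ be a continuous character that is **trivial on $G_v$ for every $v\in\Sigma$**. Define
$$\widetilde C^j(G^Q,T_B(\psi))=C^j(G^Q,T_B(\psi))\oplus\bigoplus_{v\in\Sigma}C^{j-1}(G_v,T_B)\oplus(U^j\otimes B),$$
$$d(\xi,\eta,u)=(d\xi,\ \operatorname{res}\xi-d\eta-iu,\ du).$$
Write $\widetilde H^j$ for its cohomology. No condition is imposed at $Q$.

We use Poitou–Tate duality and two standard facts ([Ne], [FK, §1.6]).

- These complexes are perfect and commute with derived base change in $B$.
- The cone of inflation $\widetilde C(G,T)\to\widetilde C(G^Q,T)$ is quasi-isomorphic to the following complex, in degrees $1,2$:
$$\bigoplus_{q\in Q}\bigl[T\xrightarrow{\,1-q^{-1}\mathrm{Frob}_q\,}T\bigr]. \tag{2}$$

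Let $\overline{\mathcal F}_v$ be the $\kappa$-span of the image of $\mathcal F_v$ in $H^1(G_v,V)$. Define
$$X=\{x\in H^1(G,V):\operatorname{loc}_vx\in\overline{\mathcal F}_v\ \forall v\in\Sigma\},$$
$$Y=\{y\in H^1(G,V'):\operatorname{loc}_vy\perp\overline{\mathcal F}_v\ \forall v\in\Sigma\}.$$
Put $a=\dim X$ and $b=\dim Y$. We assume (H1)–(H3) until the end of §6.

**Lemma 1.**

1. *If $B$ is free over $R$, then $\widetilde H^1(G^Q,T_B(\psi))$ is the submodule of $H^1(G^Q,T_B(\psi))$ with localisations in $\mathcal F_v\otimes B$ for $v\in\Sigma$.*
2. *$\widetilde H^2(G,T)=\mathfrak X_{\mathcal F}$.*
3. *$\widetilde H^1(G,V)=X$ and $\widetilde H^2(G,V)=Y^*$. The other groups $\widetilde H^j(G,V)$ vanish.*

*Proof.* There is a triangle
$$\widetilde C(G^Q,T_B(\psi))\to C(G^Q,T_B(\psi))\to U^-\otimes^{\mathbf L}B.$$
With (1), this proves part 1.

Since $H^1(U^-)$ is torsion-free, $U^-\otimes^{\mathbf L}\kappa$ has no cohomology in degrees $\le0$. By (H2), $V^G=V'^G=0$. Hence $\widetilde H^j(G,V)=0$ for $j\le0$, and $\widetilde H^1(G,V)=X$.

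As $U$ lies in degrees $\le1$, we have $\widetilde H^j=H^j_c$ for $j\ge3$, and an exact sequence
$$\textstyle\bigoplus_v\mathcal F_v\otimes B\to H^2_c(G,T_B)\to\widetilde H^2(G,T_B)\to0.$$
Poitou–Tate duality gives the remaining assertions. ∎

## 3. Commutator forms

Classes in $X$ and $Y$ restrict to homomorphisms on $H$. For $g,g'\in H$, define a bilinear form on $X\times Y$ by
$$\omega_{g,g'}(x,y)=\langle x(g'),y(g)\rangle-\langle x(g),y(g')\rangle .$$
Here and below we fix a basis of $\mathbf Z_p(1)$. Let $\mathcal B$ be the $\kappa$-span of these forms.

**Lemma 2.** *There are bases $(x_j)$ of $X$ and $(y_k)$ of $Y$ for which $\mathcal B$ contains every Hankel form, that is, every form $(x_j,y_k)\mapsto w_{j+k}$ with $w_l\in\kappa$.*

*Proof.* First suppose $V\not\cong V'$. Let
$$W\subset(X^*\otimes V)\oplus(Y^*\otimes V')$$
be the span of the evaluation maps at elements of $H$. It is $G$-stable, since $x(\gamma g\gamma^{-1})=\gamma x(g)$. By absolute irreducibility,
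$$W=(X_0\otimes V)\oplus(Y_0\otimes V')$$
for subspaces $X_0\subset X^*$ and $Y_0\subset Y^*$. By (H3), no nonzero class vanishes on $H$. So $X_0=X^*$ and $Y_0=Y^*$.

The form $\omega_{g,g'}$ is bilinear in the two evaluation maps. We may therefore replace them by any two elements of $W$ and stay in $\mathcal B$. Take $(\ell_1\otimes v,0)$ and $(0,\ell_2\otimes v')$ with $\langle v,v'\rangle=1$. This gives $\pm\ell_1(x)\ell_2(y)$, so $\mathcal B$ contains all bilinear forms.

Now suppose $V\cong V'$. The resulting pairing on $V$ is alternating, by Schur's lemma and (H1). Regard $X$ and $Y$ as subspaces of $Z=X+Y\subset H^1(G,V)$. As before, the evaluation maps span $Z^*\otimes V$. Taking $\ell_1\otimes v$ and $\ell_2\otimes v'$ gives, up to sign,
$$\ell_1(x)\ell_2(y)+\ell_2(x)\ell_1(y).$$
Since $p$ is odd, $\mathcal B$ contains the restriction of every symmetric form on $Z$.

Choose bases of $X$ and $Y$ that begin with a common basis of $X\cap Y$. A Hankel form is then symmetric on $X\cap Y$, so it extends to a symmetric form on $Z$. ∎

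Choose pairs $(g_i,g_i')$ in $H$, for $1\le i\le\nu$, whose forms span $\mathcal B$, with $g_1=g_1'=1$. Put
$$\sigma_i=\sigma\cdot g_ig_i'g_i^{-1}g_i'^{-1}.$$
Each $\sigma_i$ acts on $V$ as $\sigma$ does. It also fixes $K_\Sigma$, because $K_\Sigma/\mathbf Q(\mu_{p^\infty})$ is abelian.

## 4. Patching along ultraprimes

**The primes.** Choose decreasing open normal subgroups $N_n\subset G$ with trivial intersection, such that $N_n$ fixes $\mu_{p^n}$ and $\ell^{1/p^n}$ for all $\ell\in\Sigma$. By Chebotarev, choose a set $Q_n=\{q_{n,1},\dots,q_{n,\nu}\}$ of distinct primes outside $\Sigma$, and decomposition groups at them, with
$$\mathrm{Frob}_{q_{n,i}}\in\sigma_iN_n.$$
Fix a non-principal ultrafilter $\mathcal U$ on $\mathbf N$. In the language of [Sw, LZ25], the sequence $(q_{n,i})_n$ is an ultraprime with Frobenius $\sigma_i$.

Let $q=q_{n,i}$. Then $q\equiv1\pmod{p^n}$, and every $\ell\in\Sigma$ is a $p^n$-th power modulo $q$. So $\Sigma$ splits completely in the degree $p^n$ subfield of $\mathbf Q(\mu_q)$. Let $\chi_{n,i}:G^{Q_n}\to\mathbf Z/p^n$ cut out this field. It is totally ramified at $q$, so by local duality we may normalise it so that
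$$\operatorname{inv}_q(\chi_{n,i}\cup z)=z(\mathrm{Frob}_q) \tag{3}$$
for all unramified homomorphisms $z:G_q\to\mu_{p^n}$. By linearity, (3) holds with coefficients $B(1)$ whenever $p^nB=0$.

Put
$$S=R[[t_1,\dots,t_\nu]],\qquad S_n=S/\bigl((1+t_i)^{p^n}-1\bigr)_i,\qquad\psi_n=\prod_i(1+t_i)^{\chi_{n,i}}.$$
Thus $S_n$ is the group ring of the compositum $F_n$ of these $\nu$ fields.

**Finite level.** Let $P$ be a minimal finite free complex over $R$ representing $\widetilde C(G,T)$. Let $P_n$ be one over $S_n$ representing $\widetilde C(G^{Q_n},T_{S_n}(\psi_n))$. Represent inflation by a chain map
$$\iota_n:P\to P_n/(t).$$
Reducing (2) modulo the maximal ideal shows that the ranks and degrees of the $P_n$ are bounded independently of $n$. Using adjugate matrices in (2), we see that multiplication by
$$e_n=\prod_{q\in Q_n}\det(1-q^{-1}\mathrm{Frob}_q\mid T)$$
is null-homotopic on the cone of $\iota_n$. Choose such a homotopy.

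Let $\mathbf c\in P^1$ be a cocycle representing $c$. By Shapiro's lemma and Lemma 1(1), the class over $F_n$ in the definition of an $\mathcal F$-norm gives a cocycle $\mathbf c_n\in P_n^1$. By Lemma 1(1) again, the norm relation becomes
$$\mathbf c_n(0)=e_n\,\iota_n\mathbf c+d\mathbf b_n \tag{4}$$
for some $\mathbf b_n\in P_n^0/(t)$.

**The limit.** The ranks of the $P_n$ are constant for $\mathcal U$-many $n$. Choose bases, lift matrix entries from $S_n$ to $S$, and take $\mathcal U$-limits in the compact rings $S$ and $R$. The kernels of $S\to S_n$ tend to zero, so all the matrix identities persist.

We obtain a finite free complex $P_\infty$ over $S$, a cocycle $\mathbf c_\infty$, and a chain map $\iota:P\to P_\infty/(t)$. They satisfy the limit of (4). Modulo any open ideal, they agree with the data at level $n$ for $\mathcal U$-many $n$.

The element
$$e=\lim e_n=\prod_i\det(1-\sigma_i\mid T)$$
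is a unit in $D$, by (H2). Multiplication by $e$ is null-homotopic on the cone of $\iota$. Hence $\iota\otimes D$ is a homotopy equivalence.

Extend scalars to the regular local ring $\mathbb S=D[[t_1,\dots,t_\nu]]$, whose residue field is $\kappa$. By Lemma 1(3), a minimal complex homotopy equivalent to $P_\infty\otimes\mathbb S$ has the form $\mathbb S^a\to\mathbb S^b$, in degrees $1,2$. We have proved the following.

**Proposition 3.** *There are a matrix $\mathbf M:\mathbb S^a\to\mathbb S^b$ with entries in the maximal ideal, and a vector $\mathbf v\in\ker\mathbf M$, such that*
$$\ker\mathbf M(0)=\mathrm{Sel}_{\mathcal F,\mathfrak p},\qquad\operatorname{coker}\mathbf M(0)=\mathfrak X_{\mathcal F,\mathfrak p},\qquad\mathbf v(0)=ec.$$

Write
$$\mathbf M\equiv\sum_it_ih_i\pmod{\mathfrak p\mathbb S+(t)^2}.$$
Through $\iota$, each $h_i$ is a map $X\to Y^*$, that is, a bilinear form on $X\times Y$. It is the connecting homomorphism for the specialisation to $\kappa[\epsilon]/(\epsilon^2)$ that sends $t_i$ to $\epsilon$ and the other variables to $0$.

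## 5. The first-order term

**Proposition 4.** *We have $h_i-h_1=\omega_{g_i,g_i'}$ for every $i$.*

We first extend the duality pairing to level $Q$.

**Lemma 5.** *Let $y\in Z^1(G,T'_A)$ have class in $Y$. Let $B$ be a finite quotient ring of $A$. Suppose that the reduction of $y$ to $T'_B$ vanishes identically on $G_q$ for each $q\in Q$.*

*Given a $2$-cocycle $(\xi,\eta,0)$ of $\widetilde C(G^Q,T_B)$, choose $\theta\in C^2(G^Q,B(1))$ with $d\theta=\xi\cup y$, and put*
$$\lambda_y(\xi,\eta,0)=\sum_{v\in\Sigma}\operatorname{inv}_v(\eta_v\cup y-\theta)-\sum_{q\in Q}\operatorname{inv}_q(\theta).$$
*This defines a linear form on $\widetilde H^2(G^Q,T_B)$. On classes inflated from $G$, it is the Poitou–Tate pairing with $y$.*

*Proof.* The cochain $\theta$ exists because $\operatorname{cd}_pG^Q\le2$. Each local expression is a cocycle. Global reciprocity shows that the sum is independent of $\theta$.

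For the coboundary of $(\xi',\eta',u)$, take $\theta=\xi'\cup y$. The terms at $Q$ are zero. The term at $v\in\Sigma$ is $-\operatorname{inv}_v(iu\cup y)$, which vanishes because $y\perp\mathcal F_v$. So $\lambda_y$ is defined on cohomology.

For an inflated cocycle, take $\theta$ inflated from $G$. It is unramified at $Q$, so its invariants there vanish. What remains is the usual cochain formula for the Poitou–Tate pairing, whose sign we fix by this formula. ∎

*Proof of Proposition 4.* Fix $x\in X$ and $y\in Y$. By bilinearity, we may scale them by nonzero elements of $A$. So we may represent them by a cocycle $(x,\eta,u)$ of $\widetilde C(G,T_A)$ and a cocycle $y\in Z^1(G,T'_A)$. Since $\sigma-1$ is invertible on $V$ and $V'$, we may scale again and subtract coboundaries to arrange that $x(\sigma)=y(\sigma)=0$. Both cocycles kill commutators of elements of $H$, so
$$x(\sigma_i)=y(\sigma_i)=0\quad\text{for all }i. \tag{5}$$

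*Step 1: a Heisenberg cochain.* The local invariants of $x\cup y$ vanish, by the definitions of $X$ and $Y$. The map
$$H^2(G,A(1))\to\bigoplus_{v\in\Sigma}H^2(G_v,A(1))$$
is injective. For coefficients $\mu_{p^k}$, this follows from $\operatorname{Pic}\mathbf Z[1/\Sigma]=0$ and the Hasse principle for the Brauer group. For $A(1)$, it follows by taking finite sums and inverse limits.

So there is a continuous cochain $z:G\to A(1)$ with $dz=x\cup y$. Explicitly,
$$z(gg')=z(g)+gz(g')-\langle x(g),gy(g')\rangle. \tag{6}$$
Let $g,g'\in H$ and $k=gg'g^{-1}g'^{-1}$. Then $x(k)=0$ and $gg'=k\,g'g$, so (6) gives
$$z(k)=z(gg')-z(g'g)=\omega_{g,g'}(x,y).$$
Since $x(\sigma)=0$, equation (6) also gives $z(\sigma k)=z(\sigma)+z(k)$. Therefore
$$z(\sigma_i)-z(\sigma_1)=\omega_{g_i,g_i'}(x,y).$$
It remains to show that $h_i(x,y)=z(\sigma_i)$.

*Step 2: passage to finite level.* Let $\delta_i$ be the connecting homomorphism of $P_\infty\otimes_SA$ in the direction $t_i$. It is induced by the coefficient of $t_i$ in the differential. Since $\iota\otimes\kappa$ is a quasi-isomorphism, there are $0\ne\alpha\in A$ and $w\in\widetilde H^2(G,T_A)$ with
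$$\alpha\,\delta_i(\iota x)=\iota w\quad\text{in }H^2(P_\infty\otimes_SA). \tag{7}$$
By definition, $\alpha\,h_i(x,y)=\langle w,y\rangle$.

Let $B$ be the quotient of $A$ by an open ideal. For $\mathcal U$-many $n$, the following all hold:

- $p^nB=0$;
- the action on $T_B$ and the reductions of $x,y,z$ factor through $G/N_n$;
- the reduction of (7) holds for $P_n$ and $\iota_n$.

Fix such an $n$ and put $\chi=\chi_{n,i}$. In the direction $t_i$, the character $\psi_n$ specialises to $1+\epsilon\chi$. Twisting by it changes the differential of a global cochain $\xi$ by $\epsilon\,\chi\cup\xi$. It does not change the local terms at $\Sigma$. Hence (7) becomes
$$\alpha\,[(\chi\cup x,0,0)]=\inf(w)\quad\text{in }\widetilde H^2(G^{Q_n},T_B). \tag{8}$$

*Step 3: evaluation.* The image of $G_{q_{n,j}}$ in $G/N_n$ is generated by $\sigma_j$. By (5), the reduction of $y$ vanishes on each of these groups, so Lemma 5 applies. By (6), the reduction of $z$ restricts to an unramified homomorphism on each of them.

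For the cocycle $(\chi\cup x,0,0)$, we may take $\theta=-\chi\cup z$. The terms at $\Sigma$ vanish because $\chi$ is zero there. The terms at $q_{n,j}$ with $j\ne i$ vanish because $\chi$ and $z$ are both unramified there. By (3), the remaining term is $z(\sigma_i)$.

Applying $\lambda_y$ to (8) gives $\alpha z(\sigma_i)=\langle w,y\rangle$ in $B$. This holds for every $B$, and hence in $A$. Dividing by $\alpha$ gives $h_i(x,y)=z(\sigma_i)$. ∎

## 6. Proof of Theorem A

By Lemma 2 and Proposition 4, the span of the $h_i$ contains all $b\times a$ Hankel matrices. Let $\overline{\mathbf M}$ be the reduction of $\mathbf M$ to $\kappa[[t]]$, and let $\mathbf M_1=\sum t_ih_i$ be its linear part. Every nonzero minor of $\mathbf M_1$ is the initial form of the corresponding minor of $\overline{\mathbf M}$. If $a=0$ or $b=0$, the theorem is immediate from Proposition 3.

**Case $a\le b$.** The Hankel matrix with $w_{a+1}=1$ and all other $w_l=0$ has rank $a$. So $\mathbf M$ has a nonzero $a\times a$ minor and is injective. Hence $\mathbf v=0$, and $c=0$ in $\mathrm{Sel}_{\mathcal F,\mathfrak p}$.

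**Case $a>b$.** Consider the Hankel matrices with $w_l=0$ unless $b+1\le l\le a+1$. They form a space of dimension $a-b+1$. The rows of such a matrix are the $b$ successive shifts of $(w_{b+1},\dots,w_{a+1})$, padded with zeros. So every nonzero matrix of this kind has rank $b$, over any extension of $\kappa$.

It follows that the cone in $\mathbf A^\nu_\kappa$ defined by the maximal minors of $\mathbf M_1$ meets some linear subspace of dimension $a-b+1$ only at the origin. The cone therefore has codimension at least $a-b+1$.

Let $I\subset\mathbb S$ be the ideal of maximal minors of $\mathbf M$. The tangent cone of $\kappa[[t]]/\overline I$ lies in the cone just considered. Hence
$$\dim\mathbb S/I\le\dim D+\dim\kappa[[t]]/\overline I\le\dim\mathbb S-(a-b+1).$$
Since $\mathbb S$ is regular, $I$ has grade at least $a-b+1$. By the Buchsbaum–Rim theorem [Ei, Theorem A2.10], the sequence
$$\textstyle\bigwedge^{b+1}\mathbb S^a\longrightarrow\mathbb S^a\xrightarrow{\ \mathbf M\ }\mathbb S^b$$
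is exact. The nonzero entries of the first map are maximal minors of $\mathbf M$, up to sign. Thus $\mathbf v\in I\,\mathbb S^a$.

Set $t=0$. The image of $I$ in $D$ is $J=\operatorname{Fitt}_D(\mathfrak X_{\mathcal F,\mathfrak p})$, so
$$ec\in JD^a\cap\ker\mathbf M(0).$$
The kernel is a direct summand of $D^a$, so this intersection equals $J\cdot\mathrm{Sel}_{\mathcal F,\mathfrak p}$. Since $e$ is a unit, Theorem A follows. ∎

## 7. Proof of Theorem B

**Lemma 6.** *Let $\overline T$ be a two-dimensional absolutely irreducible representation of $G$ over a finite field of characteristic $p$. Then some $\sigma\in G$ fixing $K_\Sigma$ has no eigenvalue $1$ on $\overline T$.*

*Proof.* Let $N\subset G$ be the subgroup fixing $\mu_{p^\infty}$. Suppose that every element of $N$ has eigenvalue $1$. The restriction $\overline T|_N$ is semisimple by Clifford's theorem, so it is $1\oplus\det$ by Brauer–Nesbitt. Then $\overline T^N$ is nonzero and $G$-stable, so $N$ acts trivially. This is impossible, because $G/N$ is abelian.

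So some element of $N$ has no eigenvalue $1$. Replace it by its prime-to-$p$ part in the procyclic group it generates. The eigenvalues are unchanged, and the new element fixes the pro-$p$ extension $K_\Sigma/\mathbf Q(\mu_{p^\infty})$. ∎

**Proof of B(1).** Let $\Lambda=\mathcal O[[\operatorname{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)]]$. Recall that
$$\mathbf H^j(T)=\varprojlim_n H^j(\mathbf Z[\mu_{p^n},1/p],T),$$
and that $Z(f,T)$ is the module of zeta elements. All stable lattices are homothetic, so we may use Kato's lattice. We need two of his results.

- $\mathbf H^2(T)$ is torsion. For $p$ odd and $\overline T$ irreducible, $\mathbf H^1(T)$ is free of rank one [Ka, Theorem 12.4].
- $Z(f,T)$ has a finite-index submodule $Z\subset\mathbf H^1(T)$ generated by the bottom Iwasawa classes of integral Euler systems for $T$ [Ka, Theorem 12.6 and Example 13.3].

Freeness and finiteness of the index give $Z(f,T)\subset\mathbf H^1(T)$.

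Let $R$ be the local factor of $\Lambda$ to which $\mathfrak p$ belongs. Let $\mathbf T=T\otimes R$, twisted by the inverse tautological character. Take one of the generators $c$ of $Z$, with its set $\Sigma$ of bad primes, and put $\mathcal F_v=H^1(\mathbf Q_v,\mathbf T)$ for all $v\in\Sigma$. Then $c$ is an $\mathcal F$-norm.

We check the hypotheses of Theorem A at $\mathfrak p$. The representation $\overline T$ is odd and irreducible, hence absolutely irreducible. So its twist $V$ is absolutely irreducible too. Lemma 6 gives (H2).

Choose $\gamma\in G$ acting trivially on $\overline T$ and $\mu_p$, but nontrivially on $\mu_{p^\infty}$. It acts on $V$ by a scalar $u\in\kappa^\times$ of infinite order, and on $V'$ by $u^{-1}$. So $V\not\cong V'$, which completes (H1). The image of $\gamma$ in $G/H$ is central, so Sah's lemma gives (H3).

By Poitou–Tate duality and localisation, $\mathfrak X_{\mathcal F}$ and $\mathrm{Sel}_{\mathcal F}$ differ from the $R$-components of $\mathbf H^2(T)$ and $\mathbf H^1(T)$ only by local terms that are finitely generated over $\mathbf Z_p$. These terms vanish at $\mathfrak p$. Applying Theorem A to each generator gives
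$$Z(f,T)_{\mathfrak p}=Z_{\mathfrak p}\subset\operatorname{Fitt}(\mathbf H^2(T)_{\mathfrak p})\cdot\mathbf H^1(T)_{\mathfrak p},$$
which is the required inequality. ∎

**Proof of B(2).** The CM case is due to Rubin [Ru91]. The case of reducible $E[p]$ is due to Castella–Grossi–Skinner [CGS] and Keller–Yin [KY]. So assume that $E$ is not CM and that $E[p]$ is irreducible.

*Upper bound.* Poitou–Tate duality and the Coleman map give, at each height-one prime,
$$\operatorname{length}X(E/\mathbf Q_\infty)_{\mathfrak p}-\operatorname{ord}_{\mathfrak p}L_p(E)=\operatorname{length}\mathbf H^2(T)_{\mathfrak p}-\operatorname{length}(\mathbf H^1(T)/Z(f,T))_{\mathfrak p}.$$
This is the computation of [Ka, §17.13], with the Tate twist used there. It needs the image hypothesis only for the conclusions of [Ka, Theorem 12.5(4)], which B(1) supplies at $\mathfrak p\ni p$. Together with [Ka, Theorem 17.4(2)] at the other primes, we obtain
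$$L_p(E)\in\operatorname{char}X(E/\mathbf Q_\infty). \tag{9}$$

*Lower bound.* Choose an imaginary quadratic field $K$ in which $2$, $p$ and all bad primes of $E$ split. Then $K\not\subset\mathbf Q(E[p])$, so $E[p]$ is absolutely irreducible over $K$. Let $K_\infty$ be the $\mathbf Z_p^2$-extension of $K$. Under these hypotheses, and without (τ), [YZ, Theorem 1.2(1)] gives the integral inclusion
$$\operatorname{char}X(E/K_\infty)\subset(\mathcal L_p^{\rm PR}(E/K)).$$

Specialise to the cyclotomic line. Up to a unit, $\mathcal L_p^{\rm PR}(E/K)$ becomes $L_p(E)L_p(E^K)$ [CGS, §2.2]. By the ordinary control theorem, the coinvariants of $X(E/K_\infty)$ are pseudo-isomorphic to $X(E/\mathbf Q_\infty)\oplus X(E^K/\mathbf Q_\infty)$. Fitting ideals commute with specialisation, and the characteristic ideal is the smallest principal ideal containing the Fitting ideal. Therefore
$$\operatorname{char}X(E/\mathbf Q_\infty)\cdot\operatorname{char}X(E^K/\mathbf Q_\infty)\subset(L_p(E)L_p(E^K)).$$
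The inclusion (9) holds for both $E$ and $E^K$, and the characteristic ideals are nonzero. So equality holds for each curve. ∎

## 8. Proof of Theorem C

**Lemma 7.** *Every twist $V$ of $M^*$ by a continuous $p$-adic character satisfies (H1)–(H3). It has no nonzero vector fixed by $G_{\mathbf Q^{\rm ab}}$.*

*Proof.* Over $\overline{\mathbf Q}_p$, write $M^*=W_1\otimes W_2$, where $W_1$ comes from a non-CM form of weight at least $2$. Both factors are irreducible, and the Zariski closure of the image on $W_1$ contains $\mathrm{SL}_2$ [Ri].

Let $\mathbf G$ be the Zariski closure of the image in $\mathrm{GL}(W_1)\times\mathrm{GL}(W_2)$. It is reductive. The derived group of its identity component is $\mathrm{SL}_2\times1$, or $\mathrm{SL}_2\times\mathrm{SL}_2$, or the graph of an isomorphism. In the last case, the two adjoint representations would agree on an open subgroup. This is impossible, since their Hodge–Tate weights are $0,\pm(r-1)$ and $0,\pm(r'-1)$. Hence $\mathbf G\supset\mathrm{SL}_2\times1$.

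*(H1).* A stable subspace has the form $W_1\otimes W$ with $W\subset W_2$ stable, so $V$ is absolutely irreducible. A symmetric form invariant under $\mathrm{SL}_2\times1$ must be a multiple of the product of the alternating forms on $W_1$ and $W_2$. Complex conjugation preserves this product, since both $W_i$ are odd. So the multiplier of such a form is not the cyclotomic character.

*(H2).* The second derived subgroup $G''$ fixes $K_\Sigma$ and is killed by every character. Its Zariski closure contains $\mathrm{SL}_2\times1$, and hence an element acting as $-1$ on $V$. So $\det(1-\sigma\mid V)$ does not vanish identically on $G''$. This also proves the last assertion of the lemma.

*(H3).* The $p$-adic Lie group $G/H$ acts faithfully and semisimply on $V\oplus\mathbf Q_p(1)$, so its Lie algebra $\mathfrak g$ is reductive. Because of the $\mathrm{SL}_2$ factor, $V$ and $V'$ have no $\mathfrak g$-invariants. A reductive Lie algebra has no cohomology in a semisimple module without invariants. Lazard's comparison theorem now gives (H3). ∎

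**The Beilinson–Flach input.** Let $V=M^*(1-s)$, with $r'\le s\le r-1$. Choose a Hecke root of smallest slope for each form. The resulting triangulations give saturated $(\varphi,\Gamma)$-submodules
$$\mathcal D^{++}\subset\mathcal D^+\subset\mathbf D^\dagger_{\rm rig}(V)$$
of ranks $2$ and $3$ [LZ25, §9.2]. By (P), all graded pieces have vanishing $H^0$ and $H^2$. The Hodge–Tate weights of $\mathcal D^{++}$ are exactly the positive weights of $V$. Consequently
$$H^1_{\rm f}(\mathbf Q_p,V)=H^1(\mathcal D^{++})\subset H^1(\mathcal D^+)\subset H^1(\mathbf Q_p,V),$$
and these spaces have dimensions $2$, $3$ and $4$.

We quote the following from [LZ16, §§7.1, 8.1]; see also [LZ25, §§7.3, 9.4]. For each integer $\mathsf c>1$ prime to $6pN_fN_g$, there is an Euler system for a lattice $T\subset V$ with these properties.

- Its classes lie in $H^1_{\rm f}$ away from $p$, and come from $\mathcal D^+$ at $p$.
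- Its bottom class $c$ has nonzero image in $H^1(\mathcal D^+)/H^1(\mathcal D^{++})$, provided that
$$\bigl(\mathsf c^2-\mathsf c^{2s+2-r-r'}(\varepsilon_f\varepsilon_g)(\mathsf c)^{-1}\bigr)\,L(f,g,s)\ne0. \tag{10}$$

These are construction and reciprocity results, and they do not use (τ). Bounding denominators and torsion uniformly needs only the absence of $G_{\mathbf Q^{\rm ab}}$-invariants [LZ16, Proposition 2.4.7], which Lemma 7 provides.

**Proof of C(1).** First suppose that $2s\ne r+r'$ or $\varepsilon_f\varepsilon_g\ne1$. Then we can choose $\mathsf c$ satisfying (10). Let $\Sigma$ be the set of primes dividing $\mathsf cpN_fN_g$. Define $\mathcal F_p$ as the preimage of $H^1(\mathcal D^+)$, and $\mathcal F_\ell$ as the preimage of $H^1_{\rm f}(\mathbf Q_\ell,V)$ for $\ell\ne p$.

These conditions are compatible with corestriction, so $c$ is a non-torsion $\mathcal F$-norm. Theorem A, with $R=\mathcal O$ and $\mathfrak p=0$, gives $Y=0$.

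Let $y\in H^1_{\rm f}(\mathbf Q,V')$, where $V'=M(s)$. Global reciprocity shows that $\operatorname{loc}_py$ is orthogonal to $\operatorname{loc}_pc$. It is also orthogonal to $H^1_{\rm f}(\mathbf Q_p,V)$. These together span $H^1(\mathcal D^+)$, so $y\in Y=0$. Thus $H^1_{\rm f}(\mathbf Q,V')=0$. The Greenberg–Wiles formula then gives
$$\dim H^1_{\rm f}(\mathbf Q,V)=\dim H^1_{\rm f}(\mathbf Q_p,V)-\dim H^0(\mathbf R,V)=2-2=0.$$

In the remaining case the levels are coprime, so $L(f,g,s)$ is the primitive $L$-function. The functional equation gives $L(\bar f,\bar g,s-1)\ne0$. The case already proved applies to $(\bar f,\bar g,s-1)$, and it concerns the same two Selmer groups. ∎

**Proof of C(2).** Let $R$ be the local factor of $\Lambda$ to which $\mathfrak p$ belongs. Let $\mathbf T$ be the cyclotomic deformation over $R$ of a lattice in $M^*$. By ordinarity, the submodules above come from subrepresentations $\mathbf T^{++}\subset\mathbf T^+$.

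Put $\mathcal F_p=H^1(\mathbf Q_p,\mathbf T^+)$ and $\mathcal G_p=H^1(\mathbf Q_p,\mathbf T^{++})$, and impose no condition at the other primes of $\Sigma$. Then $\mathfrak X_{{\rm Gr},\mathfrak p}=\mathfrak X_{\mathcal G,\mathfrak p}$. By (P), $H^1(\mathbf Q_p,\mathbf T/\mathbf T^+)$ is torsion-free, so $\mathcal F_p$ has torsion-free quotient.

By [KLZ, Theorems A and B, §§11.4, 11.6], the $\Lambda$-adic Beilinson–Flach class $c$ is an $\mathcal F$-norm, and the Coleman map
$$\operatorname{Col}:(\mathcal F_p/\mathcal G_p)_{\mathfrak p}\hookrightarrow R_{\mathfrak p}$$
sends it, up to a unit, to $L_p(f,g)$ times the interpolation of the first factor in (10). We can choose $\mathsf c$ so that this factor is a unit at $\mathfrak p$. The only exception is when $\varepsilon_f\varepsilon_g=1$ and $\mathfrak p$ corresponds to a character whose square is $\chi_{\rm cyc}^{r+r'-2}$. There are at most two such characters.

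We may assume $L_p(f,g)\ne0$ in $R_{\mathfrak p}$, so that $c$ is not torsion. Let $\pi$ be a uniformiser of $R_{\mathfrak p}$. By Lemma 7 and Theorem A, the length $l$ of $\mathfrak X_{\mathcal F,\mathfrak p}$ is finite, and $c=\pi^lc'$ for some $c'\in\mathrm{Sel}_{\mathcal F,\mathfrak p}$. The Poitou–Tate sequence
$$\mathrm{Sel}_{\mathcal F}\to\mathcal F_p/\mathcal G_p\to\mathfrak X_{\mathcal G}\to\mathfrak X_{\mathcal F}\to0$$
now gives
$$\operatorname{length}\mathfrak X_{\mathcal G,\mathfrak p}\le l+\operatorname{ord}_{\mathfrak p}\operatorname{Col}(c')=\operatorname{ord}_{\mathfrak p}L_p(f,g).\qquad∎$$
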